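\documentclass{article}
\usepackage{amsmath,amssymb,amsthm,mathrsfs,geometry,hyperref}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\ud}{\,\mathrm d}
\newcommand{\eps}{\varepsilon}
\newcommand{\mean}[1]{\langle #1\rangle}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\re}{Re}
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{assumption}[theorem]{Assumption}
\numberwithin{equation}{section}

\title{Observability of waves across interfaces:\\ a necessary and sufficient multiplier condition}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We characterize stable observability for the wave equation with a scalar coefficient that jumps across smooth closed interfaces. No restriction is placed on the shape of the interfaces, the sign of the jumps or the position of the observation set. An observability inequality holds uniformly under piecewise $\mathscr C^1$-small perturbations of the coefficient if and only if some function on phase space increases along the unobserved rays and satisfies an explicit $2\times2$ matrix inequality where the rays split. For generic coefficients, this condition is equivalent to observability itself. It therefore plays for transmission problems the role of the geometric control condition. We also show that observability can fail although every ray sends a fixed part of its energy to the observation set, and we prove observability for any finite family of convex inclusions which are slightly faster than the background.
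\end{abstract}

\setcounter{tocdepth}{2}
\tableofcontents

\section{Introduction}

\subsection{Main results}

This article is concerned with the observation of waves in a medium made of several materials. Let $\Omega\subset\R^d$, $d\geq2$, be a smooth bounded connected open set, and let $S\subset\Omega$ be a smooth compact hypersurface, not necessarily connected. We denote by $\Omega_j$ the components of $\Omega\setminus S$, and we call $W=S\cup\partial\Omega$ the set of \emph{walls}. We consider
\begin{equation}\label{wave}
\left\{\begin{array}{ll}
\partial_{tt}y-\dv(a\nabla y)=0&\text{in }(0,T)\times\Omega,\\
y=0&\text{on }(0,T)\times\partial\Omega,\\
(y,\partial_ty)|_{t=0}=(y_0,y_1)&\text{in }\Omega,
\end{array}\right.
\end{equation}
with a coefficient in the following class.

\begin{assumption}\label{ass}
On each $\Omega_j$, the function $a$ coincides with a positive function $a_j\in\mathscr C^1(\overline{\Omega_j})$. The two traces of $a$ are different at every point of $S$.
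\end{assumption}

These coefficients form an open subset $\mathscr A$ of the Banach space $\prod_j\mathscr C^1(\overline{\Omega_j})$. For data in $H^1_0(\Omega)\times L^2(\Omega)$, the energy $E=\int_\Omega(a|\nabla y|^2+|\partial_ty|^2)\ud x$ is constant, and the normal derivative $\partial_\nu y$ belongs to $L^2((0,T)\times\partial\Omega)$; see \cite{Lions,EIMO}.

We fix real weights $\chi\in\mathscr C^0(\overline\Omega)$ and $\theta\in\mathscr C^0(\partial\Omega)$, not both identically zero, and set $\omega=\{\chi\neq0\}$ and $\Gamma=\{\theta\neq0\}$. The coefficient $a$ is called \emph{observable} if there are $T,C>0$ such that all finite energy solutions satisfy
\begin{equation}\label{obs}
E\leq C\int_0^T\Big(\|\chi\,\partial_ty\|^2_{L^2(\Omega)}+\|\theta\,a\,\partial_\nu y\|^2_{L^2(\partial\Omega)}\Big)\ud t .
\end{equation}
It is called \emph{stably observable} if \eqref{obs} holds, with the same $T$ and $C$, for all coefficients in a neighborhood of $a$ in $\mathscr A$.

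Without interfaces, the problem is settled by the geometric control condition, which asks that every ray be observed. For smooth coefficients, this condition is sufficient by the theorem of Bardos, Lebeau and Rauch \cite{BLR}, and necessary by that of Burq and G\'erard \cite{BG}. Burq, Dehman and Le Rousseau \cite{BDLR} proved that it gives stable observability for $\mathscr C^1$ coefficients.

With interfaces, the known results treat particular geometries. Lions \cite[Chapter 6]{Lions} used the multiplier $x\cdot\nabla y$ for a star-shaped inclusion in which waves travel faster than outside. Ervedoza, Imba, Mercado and Osses \cite{EIMO}, whose article is our starting point, extended this argument to bounded coefficients with $x\cdot\nabla a\leq\beta a$ in the sense of distributions, for some $\beta<2$. Under convexity assumptions, Carleman estimates were obtained in \cite{BMO}, and microlocal sufficient conditions in \cite{CV,Gagnon}. In the other direction, totally reflected rays can destroy observability \cite{MZ}. To our knowledge, no condition was known to be both necessary and sufficient.

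The difficulty is that a ray splits at an interface, and that two rays arriving from opposite sides interfere. Requiring that all branches of a ray be observed is too much: in a fast ball, which is covered by the result of Lions, one branch is reflected forever. Requiring that one branch be observed is too little, as Proposition \ref{prop-michelson} will show.

To state the right condition, we need some notation. The phase space $\Sigma$ is the disjoint union of the sets
\[
\Sigma_j=\{p=(x,\xi)\in\overline{\Omega_j}\times\R^d:\ a_j(x)|\xi|^2=1\}.
\]
The rays are the integral curves of
\[
X=a\,\xi\cdot\nabla_x-\tfrac12|\xi|^2\,\nabla a\cdot\nabla_\xi ,
\]
that is, the unit speed geodesics of the metric $a^{-1}\mathrm dx^2$. Let $q=(x,\eta)$, with $x\in W$ and $\eta$ tangent to $W$ at $x$. For each $\Omega_j$ adjacent to $x$, let $n_j$ be the unit normal pointing into $\Omega_j$, and set
\[
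r_j=\frac1{a_j(x)}-|\eta|^2 .
\]
The side $j$ is \emph{open} at $q$ if $r_j\geq0$. It then carries an outgoing and an incoming direction,
\[
q_j^\pm=(x,\eta\pm\sqrt{r_j}\,n_j)\in\Sigma_j ,
\]
and we set $Z_j=a_j\sqrt{r_j}$. We call $q$ \emph{transversal} if some side is open and no $r_j$ vanishes. At a point of $S$, we label the two sides $1$ and $2$ so that $a_1>a_2$, hence $r_1<r_2$. If both are open, the reflection and transmission coefficients form the orthogonal matrix
\[
\mathsf S(q)=\frac1{Z_1+Z_2}\begin{pmatrix}Z_1-Z_2&2\sqrt{Z_1Z_2}\\2\sqrt{Z_1Z_2}&Z_2-Z_1\end{pmatrix}.
\]

\begin{definition}\label{def-mult}
A \emph{multiplier} for $a$ is a family $b=(b_j)$ of real functions $b_j\in\mathscr C^1(\overline{\Omega_j}\times\R^d)$ with the following properties.
\begin{itemize}
\item[(M1)] $Xb>0$ at every point of $\Sigma$ with $x\notin\omega$.
\item[(M2)] Let $q$ be transversal, with $x\notin\omega\cup\Gamma$. If only the side $j$ is open, then $b(q_j^+)\geq b(q_j^-)$. If two sides are open, then, in the sense of symmetric matrices,
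\begin{equation}\label{LMI}
\mathsf S(q)^{\mathsf T}\begin{pmatrix}b(q_1^+)&0\\0&b(q_2^+)\end{pmatrix}\mathsf S(q)\ \geq\ \begin{pmatrix}b(q_1^-)&0\\0&b(q_2^-)\end{pmatrix}.
\end{equation}
\end{itemize}
\end{definition}

Our main result is the following.

\begin{theorem}\label{main}
A coefficient $a\in\mathscr A$ is stably observable if and only if it admits a multiplier.
\end{theorem}

\begin{corollary}\label{generic}
For all $a$ in a dense $G_\delta$ subset of $\mathscr A$, the coefficient $a$ is observable if and only if it admits a multiplier.
\end{corollary}

Nothing is assumed about the order of contact between rays and walls, about critical angles, or about uniqueness of rays.

When $S$ is empty, a multiplier is an escape function in the spirit of Morawetz, Ralston and Strauss \cite{MRS}. At an interface, the diagonal entries of \eqref{LMI} say that the average of $b$, weighted by energy, does not decrease when one ray splits. The off-diagonal entries account for interference.

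The classical choice is $b=x\cdot\xi$. It is a multiplier as soon as $x\cdot\nabla a_j<2a_j$ in each $\overline{\Omega_j}$, $x\cdot n_2\geq0$ on $S$, and $\Gamma\supset\{x\cdot\nu>0\}$; see \eqref{P2P1}. These are the hypotheses of \cite{EIMO} for the class $\mathscr A$. Theorem \ref{main} thus says that the multiplier method, once it is allowed functions that are nonlinear in $\xi$, detects every stably observable medium in $\mathscr A$.

Here is a case where such a function is needed. With two inclusions or more, the sign condition $x\cdot n_2\geq0$ fails for every choice of the origin.

\begin{proposition}\label{prop-convex}
Let $O_1,\dots,O_m$ be smooth convex open sets whose closures are disjoint and contained in $\Omega$. Assume that $\Gamma\supset\{x\in\partial\Omega:x\cdot\nu>0\}$. There is $\delta_0>0$ such that $a$ is stably observable whenever it equals $1$ outside the $O_i$ and a constant in $(1,1+\delta_0]$ in each $O_i$.
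\end{proposition}

The next example shows that interference cannot be ignored. In its statement, the energy of a ray is divided among its branches according to the squares of the entries of $\mathsf S$.

\begin{proposition}\label{prop-michelson}
There are $\Omega\subset\R^2$, $S$, $\chi$, a piecewise constant $a\in\mathscr A$ and $T_0,c>0$ with the following properties, for $\theta=0$. Every ray has a branch which enters $\omega$ before time $T_0$ with at least the fraction $c$ of its energy. Nevertheless, \eqref{obs} fails for all $T$ and $C$.
\end{proposition}

\subsection{Additional comments}

\paragraph{Sufficiency.} This half of Theorem \ref{main} follows a familiar route. We use the resolvent criterion of \cite{BZ,Miller05} and semiclassical measures. Boundary identities for these measures go back to G\'erard and Leichtnam \cite{GL} and, for interfaces, to Miller \cite{Miller00}.

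\paragraph{Necessity.} This is the main part of the article. A $\mathscr C^1$-small change of $a$ can bend finitely many rays, refocus them and adjust their phases independently. It can therefore realize any pattern of interference that is compatible with the balance of energy. Stable observability then yields a linear inequality for finite networks of rays. By duality we obtain a discontinuous multiplier, and a study of glancing rays leads to a smooth one.

A similar mechanism is known in robust control, where scaled small gain conditions become necessary once the class of perturbations is large enough \cite{MT,Shamma}. We also borrow the duality between increasing functions and invariant currents from Sullivan \cite{Sullivan}, a device for equalizing weights modeled on the Maharam extension \cite{Maharam}, and Smirnov's decomposition theorem \cite{Smirnov}.

\paragraph{What is not covered.} We do not determine the minimal time in \eqref{obs}, and we do not describe the exceptional set in Corollary \ref{generic}. Matrix coefficients, and interfaces which meet each other or the boundary, are allowed in \cite{EIMO} but not here.

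\bigskip
\noindent{\bf Outline.} Section \ref{sec-prelim} rewrites condition (M2) and inequality \eqref{obs}. The two halves of Theorem \ref{main} are proved in Sections \ref{sec-suff} and \ref{sec-nec}. Section \ref{sec-appl} contains the proofs of Corollary \ref{generic} and of Propositions \ref{prop-convex} and \ref{prop-michelson}.

\section{Preliminary results}\label{sec-prelim}

\subsection{Wall states}

We first put (M2) in a form which also makes sense at points that are not transversal. A \emph{wall state} is a triple $w=(q,\alpha,\beta)$, where $q$ has an open side and $(\alpha,\beta)\in\C^2$, subject to the following rules.
\begin{itemize}
\item On $\partial\Omega$, we require $\alpha=0$, and we put $\beta_j=\beta$.
\item On $S$, we put $\beta_1=\beta$ and $\beta_2=-\beta$. If $r_1<0$, we require $\beta_1=ia_1\sqrt{-r_1}\,\alpha$.
\end{itemize}
The numbers $\alpha$ and $\beta_j$ represent the traces of $u$ and $-ia_j\partial_{n_j}u$, for a bounded sum $u$ of plane waves with tangential frequency $\eta$. We set
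\begin{equation}\label{JP}
J_j=\re(\alpha\overline{\beta_j}),\qquad
P_j=\frac12\Big(a_jr_j|\alpha|^2+\frac{|\beta|^2}{a_j}\Big),\qquad
c_j^\pm=\frac12\big(Z_j^{1/2}\alpha\pm Z_j^{-1/2}\beta_j\big),
\end{equation}
the amplitudes $c_j^\pm$ being defined when $r_j>0$. For real numbers $b^\pm$,
\begin{equation}\label{flux}
b^+|c_j^+|^2-b^-|c_j^-|^2=\frac{b^++b^-}2\,J_j+\frac{b^+-b^-}{2\sqrt{r_j}}\,P_j .
\end{equation}
Suppose that $q$ is transversal. If two sides are open, then $c^-\in\C^2$ is arbitrary and $c^+=\mathsf S(q)c^-$. If one side is open, then $J_j=0$ and $|c_j^+|=|c_j^-|$.

For a family $b$ of $\mathscr C^1$ functions and an open side $j$, let $\mean b_j=\frac12(b(q_j^+)+b(q_j^-))$. Let $b_j'$ be the average of $n_j\cdot\nabla_\xi b_j$ on the \emph{chord} $[q_j^-,q_j^+]$, which is a point if $r_j=0$. We define
\[
\mathcal Bb(w)=\sum_{j\text{ open}}\big(\mean b_jJ_j+b_j'P_j\big).
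\]
This function of $w$ is continuous, because $J_1=P_1=0$ when $r_1<0$. Every state is a limit of transversal states over the same $x$, obtained by shortening $\eta$. Hence, by \eqref{flux}, condition (M2) is equivalent to
\begin{equation}\label{M2bis}
\mathcal Bb(w)\geq0\quad\text{for all wall states with }x\notin\omega\cup\Gamma .
\end{equation}
We also note that $\sum_jP_j>0$ for every state with $(\alpha,\beta)\neq0$, and that on $S$
\begin{equation}\label{P2P1}
P_2-P_1=\frac{a_1-a_2}2\Big(|\eta|^2|\alpha|^2+\frac{|\beta|^2}{a_1a_2}\Big)\geq0 .
\end{equation}
For $b=x\cdot\xi$, one finds $\mathcal Bb=(x\cdot n_2)(P_2-P_1)$ on $S$, which explains the sign condition in the introduction.

\subsection{Reduction to a resolvent estimate}

Let $L_a=-\dv(a\nabla\cdot)$, with Dirichlet conditions. Its domain $D(L_a)$ consists of the functions of $H^1_0(\Omega)$ which are $H^2$ in each $\Omega_j$ and whose conormal derivative is continuous across $S$. The estimate $\|u\|_{H^2(\Omega_j)}\leq C\|L_au\|$ holds locally uniformly in $a$. Norms without index are $L^2$ norms. Consider the inequality
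\begin{equation}\label{res}
\|u\|^2\leq K\Big(h^{-2}\|(h^2L_a-1)u\|^2+\|\chi u\|^2+\|\theta\,ha\,\partial_\nu u\|^2\Big),\qquad h>0,\ u\in D(L_a).
\end{equation}
The next statement is the criterion of \cite{BZ,Miller05}. We recall its proof in order to check the uniformity.

\begin{proposition}\label{hautus}
Let $\mathscr U\subset\mathscr A$ be bounded, with elements bounded below by a fixed positive constant. Then \eqref{obs} holds on $\mathscr U$ with uniform $T$ and $C$ if and only if \eqref{res} holds on $\mathscr U$ with a uniform $K$.
\end{proposition}

\begin{proof}
The function $e^{it/h}u$ is the sum of the solution of \eqref{wave} with the same initial data and of a solution with zero data and source $e^{it/h}(L_a-h^{-2})u$. The energy norm and the normal trace of the latter are bounded by $C_T\|(L_a-h^{-2})u\|$, uniformly on $\mathscr U$. Thus \eqref{obs} implies \eqref{res}.

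Conversely, fix a nonzero real $\psi\in\mathscr C_c^\infty(0,1)$. Let $T\geq1$ and $v=\psi(t/T)y$, where $y$ is a solution with data in $D(L_a)\times H^1_0(\Omega)$. Apply \eqref{res} to the Fourier transform of $v$ in time, at the frequencies $\pm1/h$, and multiply by $h^{-2}$. By Plancherel's formula, $\int\|\partial_tv\|^2\ud t$ is bounded by $CE/T$ plus a multiple of the right-hand side of \eqref{obs}. Multiplying \eqref{wave} by $\psi(t/T)^2\overline y$ shows that $\int\|\partial_tv\|^2\ud t\geq(cT-C)E$. It remains to take $T$ large and to argue by density.
\end{proof}

\section{A multiplier gives stable observability}\label{sec-suff}

In this section we assume that $a$ has a multiplier $b$, and we prove that \eqref{res} holds uniformly near $a$.

Suppose that it does not. Then there are coefficients $a^k\to a$, numbers $h_k>0$ and functions $u_k$ such that, dropping the index $k$ from $h$ and $u$,
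\begin{equation}\label{quasi}
\|u\|=1,\qquad(h^2L_{a^k}-1)u=hf,\qquad\|f\|+\|\chi u\|+\|\theta\,ha^k\partial_\nu u\|\to0 .
\end{equation}

\medskip\noindent{\it Low frequencies.}
By Poincar\'e's inequality, $h$ is bounded. If a subsequence of $h$ has a positive limit, elliptic regularity provides an eigenfunction of $L_a$ which vanishes on $\omega$ and whose normal derivative vanishes on $\Gamma$. Unique continuation from open sets holds for Lipschitz coefficients \cite[Theorem 17.2.6]{Hormander}. By extension by zero, it also holds from Cauchy data. So the eigenfunction vanishes in one $\Omega_j$, then in the adjacent ones, and finally everywhere, which is absurd. Therefore $h\to0$. The functions $h\nabla u$ and $h^2\nabla^2u$ are bounded in each $L^2(\Omega_j)$.

\medskip\noindent{\it Bounds on the traces.}
Let $\alpha=u|_W$ and $\beta_j=-iha_j^k\partial_{n_j}u$. Let $W'$ be a component of $\partial\Omega_j$, and let $V$ be a smooth vector field equal to $n_j$ on $W'$ and to zero near the other walls. Multiplying the equation by $V\cdot\nabla\overline u$ in $\Omega_j$, we get Rellich's relation
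\[
\int_{W'}\Big(\frac{|\beta_j|^2}{a_j^k}+|\alpha|^2-a_j^k|h\nabla_W\alpha|^2\Big)\ud\sigma=O(1).
\]
On $\partial\Omega$, this bounds $\beta_j$. On $S$, we subtract the relations for the two sides. Since $a_1^k-a_2^k\geq c>0$, we obtain that $\beta_j$ and $h\nabla_W\alpha$ are bounded in $L^2$. Either relation then bounds $\alpha$.

After extraction, the functions $\mathbf 1_{\Omega_j}u$ have semiclassical measures. By the bounds above and Green's formula, these form a probability measure $\mu$ on $\Sigma$, and $\mathbf 1_{\Omega_j}h\nabla u-h\nabla(\mathbf 1_{\Omega_j}u)$ tends to zero in the semiclassical $H^{-1}$ norm. The pair $(\alpha,\beta_j)$ has a nonnegative Hermitian matrix of semiclassical measures on $T^*W$. Inserting its entries in place of $|\alpha|^2$, $\alpha\overline{\beta_j}$ and $|\beta|^2$ in \eqref{JP} defines measures $\mathrm dJ_j$ and $\mathrm dP_j$.

\medskip\noindent{\it The transport identity.}
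Near a wall, on the side $j$, we use coordinates $(x',z)$, where $z\geq0$ is the Euclidean distance to the wall. Let $(\eta,\zeta)$ be the dual variables, $\kappa$ the Jacobian, $m=\kappa a^k$ and $v=-ihm\,\partial_zu$. The equation becomes
\[
h\partial_zu=im^{-1}v,\qquad h\partial_zv=i\mathsf Ru+ih\kappa f .
\]
Here $\mathsf R$ is a symmetric second order operator in $x'$, in divergence form, with $\mathscr C^1$ coefficients. In the limit its symbol is $mr$, where $\Sigma_j=\{\zeta^2=r(x,\eta)\}$ and $r=r_j$ for $z=0$.

Let $\lambda=\phi(x)\psi(\eta)$, with $\phi,\psi$ real, smooth and compactly supported, and let $\Lambda=\frac12(\phi\,\psi(hD_{x'})+\psi(hD_{x'})\phi)$. With scalar products in $L^2(\mathrm dx')$, and up to terms containing $f$, we have
\begin{align*}
\partial_z\re(\Lambda u,v)&=\re((\partial_z\Lambda)u,v)+\frac i{2h}([\Lambda,m^{-1}]v,v)+\frac i{2h}([\Lambda,\mathsf R]u,u),\\
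\partial_z\big((\Lambda m^{-1}v,v)+(\mathsf R\Lambda u,u)\big)&=(\partial_z(\Lambda m^{-1})v,v)+(\partial_z(\mathsf R\Lambda)u,u)+\frac ih([\Lambda,m^{-1}\mathsf R]u,v),
\end{align*}
where $\partial_z\mathsf R$ is understood as a quadratic form. If $c$ ranges in a compact subset of $\mathscr C^1$, Taylor's formula in the kernel gives
\[
\frac ih[\psi(hD_{x'}),c]=\nabla_{x'}c\cdot\nabla\psi(hD_{x'})+o(1)
\]
in operator norm. If $c$ ranges in a compact subset of $\mathscr C^0$, the commutator itself is $o(1)$. We can therefore integrate over $z>0$ and pass to the limit.

Using $\zeta^2=r$, the symbols of the two right-hand sides are $\frac m2\{\zeta^2-r,\lambda\}=\kappa X\lambda$ and $m\{\zeta^2-r,\lambda\zeta\}=2\kappa X(\lambda\zeta)$. By linearity and density,
\begin{equation}\label{local}
\int_{\Sigma_j}X(\lambda_0+\lambda_1\zeta)\ud\mu+\int\lambda_0\ud J_j+\int\lambda_1\ud P_j=0
\end{equation}
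for all functions $\lambda_0,\lambda_1\in\mathscr C^1_c$ of $(x,\eta)$.

\medskip\noindent{\it Conclusion.}
By \eqref{local}, the measures $\mathrm dJ_j$ and $\mathrm dP_j$ vanish on $\{r_j<0\}$. They also vanish over $\omega$, where $\mu=0$, and over $\Gamma$, by \eqref{quasi}. On $\Sigma_j$, a polynomial in $\zeta$ coincides with a function $\lambda_0+\lambda_1\zeta$, and $X$ is tangent to $\Sigma_j$. Such polynomials are dense in $\mathscr C^1$. Away from the walls, the same computation applies without boundary terms. A partition of unity thus gives
\[
\int_\Sigma Xb\ud\mu+\sum_j\int_{\{r_j\geq0\}}\big(\mean b_j\ud J_j+b_j'\ud P_j\big)=0 .
\]
The first term is positive by (M1). Where two sides are open, the second term integrates a Hermitian form, nonnegative by \eqref{M2bis}, against a nonnegative matrix of measures. Where one side is open, we have $\mathrm dJ_j=0$, $\mathrm dP_j\geq0$ and $b_j'\geq0$. So the second term is nonnegative, a contradiction. By Proposition \ref{hautus}, $a$ is stably observable. \qed

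\section{Stable observability gives a multiplier}\label{sec-nec}

In this section we assume that \eqref{res} holds, with a fixed $K$, for all coefficients in a neighborhood of $a$. We set $\Phi=1-K\chi^2$, and we extend $\theta$ by zero on $S$. We denote by $\Sigma^\circ$ the part of $\Sigma$ which does not lie over the walls, and we write $d(p)=\dist(x,W)$.

\subsection{An inequality for networks of rays}

An \emph{$\eps$-ray} is a $\mathscr C^{1,1}$ arc in some $\overline{\Omega_j}$ which has unit speed and geodesic curvature at most $\eps$ for the metric $a^{-1}\mathrm dx^2$. It may touch the walls only at its ends, and not tangentially. We lift it to $\Sigma_j$ by $\xi=\dot x/a$. We use two kinds of \emph{elements}, made of weighted $\eps$-rays called \emph{legs}.
\begin{itemize}
\item A \emph{segment} has one leg, of weight $1$, with both ends in $\Sigma^\circ$.
\item A \emph{junction} consists of a transversal wall state and, for each open side $j$, of a leg arriving at $q_j^-$ and a leg leaving from $q_j^+$. Their weights are $|c_j^-|^2$ and $|c_j^+|^2$, and their other ends are in $\Sigma^\circ$. The base point of $q$ is the \emph{vertex} of the junction.
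\end{itemize}
The ends lying in $\Sigma^\circ$ are called \emph{ports}. A port is an \emph{entrance} or an \emph{exit} according as its leg starts or stops there, and it has the weight $\mathsf w$ of this leg. For an element $e$, we define a signed measure and a number by
\[
D_e=\sum_{\text{exits }p}\mathsf w\,\delta_p-\sum_{\text{entrances }p}\mathsf w\,\delta_p,\qquad
G_e=\sum_{\text{legs}}\mathsf w\int\Phi\ud t-K\theta^2|\beta|^2 .
\]
The last term is present only for junctions.

\begin{proposition}\label{network}
There are $\eps,C_0>0$ such that, for every finite family of elements and all $t_e\geq0$,
\begin{equation}\label{net}
\sum_et_eG_e\leq\mathcal N\Big(\sum_et_eD_e\Big),\qquad\text{where }\ \mathcal N(D)=C_0\sum_p\frac{|D(\{p\})|}{d(p)} .
\end{equation}
\end{proposition}

\begin{proof}
Fix the family and let $D=\sum t_eD_e$. We shall build a test function for \eqref{res}, for a coefficient close to $a$. Constants denoted by $C$ do not depend on the family, while those implied by $O(\cdot)$ may.

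\medskip\noindent{\it Step 1. Pairing the ports.}
Several ports with different weights may lie at the same point. To pair them, we use copies of the elements at many scales. Fix $\delta>0$ and integers $N,n$. For $0\leq k<N$, take $\lfloor nt_ee^{k\delta}\rfloor$ copies of each element $e$, with weights multiplied by $e^{-k\delta}/(nN)$. For a junction, this means multiplying $(\alpha,\beta)$ by the square root of this factor. As $n\to\infty$, the sum of $G$ over all copies tends to $\sum t_eG_e$.

Consider an original port $i$ of weight $\mathsf w_i>0$, and let $k_i=\lfloor\delta^{-1}\log\mathsf w_i\rfloor$. We assign the \emph{class} $l=k-k_i$ to its copies of index $k$. Ports of class $l$ have weights between $e^{-l\delta}/(nN)$ and $e^\delta$ times this number, and each class has total weight $O(1/N)$. If $0\leq l+k_i<N$ for every $i$, then the number of exits minus the number of entrances of class $l$ at a point $p$ is
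\[
ne^{l\delta}\big(D(\{p\})+O(\delta)\big)+O(1).
\]
The number of other nonempty classes is bounded independently of $N$ and $n$.

At each point and in each class, we pair as many exits with entrances as possible. We take $\delta$ small, then $N$ large, then $n$ large. The unpaired ports at $p$ then have total weight at most $|D(\{p\})|+O(\delta)$. Moreover, the sum over all pairs of $(\sqrt{\mathsf w}-\sqrt{\mathsf w'})^2$ is $O(\delta^2)$.

We join the legs at paired ports, and we prolong the leg at each unpaired port $p$ by a geodesic of length $c\,d(p)$, with $c$ small and fixed. This gives finitely many $\eps$-rays, possibly closed, which we call \emph{threads}. On each thread, let $f(t)$ be the square root of the weight. We smooth the jumps of $f$ on a time scale depending only on the original family, and we let $f$ decrease to zero along the prolongations. Then
\begin{align}
\sum_{\text{threads}}\int|f'|^2\ud t&\leq C\sum_p\frac{|D(\{p\})|}{d(p)}+O(\delta),\label{th1}\\
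\sum_{\text{threads}}\int\Phi f^2\ud t-K\sum_{\text{vertices}}\theta^2|\beta|^2&\geq\sum_et_eG_e-C\sum_p\frac{|D(\{p\})|}{d(p)}-O(\delta).\label{th2}
\end{align}

\medskip\noindent{\it Step 2. General position.}
We replace $a$ by a piecewise smooth coefficient $\tilde a$. We move the vertices to distinct points, with $\eta\neq0$, and replace their states by nearby states for $\tilde a$. We smooth the threads and adjust their ends and the functions $f$ accordingly. By transversality, we can arrange that the threads cross themselves and each other, away from the vertices, only finitely many times and with distinct tangent lines. There are no such crossings if $d\geq3$. All these changes can be taken so small that \eqref{th1} and \eqref{th2} persist and the curvatures are at most $2\eps$.

Near each crossing and each vertex, we interpolate between the thread and its tangent geodesic, with a cutoff on a short time interval. This change is as small as we wish in $\mathscr C^1$, and it creates no new crossing. The threads now have curvature at most $C\eps$, and they are geodesics near all crossings and vertices.

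\medskip\noindent{\it Step 3. The phases and the new coefficient.}
Near each vertex $x_v$, choose a smooth real function $\varphi_v$ on the wall, whose gradient at $x_v$ is the corresponding $\eta$. Let $(t,\mathsf y)\in\R\times\R^{d-1}$ be Fermi coordinates along a thread, for the metric $\tilde a^{-1}\mathrm dx^2$. Near an end at a vertex, solve $\tilde a|\nabla\varphi|^2=1$ with $\varphi=\varphi_v$ on the wall and $\nabla\varphi=\xi$ on the thread. Near a crossing, take any solution with $\nabla\varphi=\xi$ on the thread. Up to additive constants, these solutions have the form
\[
\varphi=t+\tfrac12Q(t)\mathsf y\cdot\mathsf y+O(|\mathsf y|^3).
\]
A partition of unity in $t$ extends them to a function of this form along the whole thread. The symmetric matrix $Q$ can still be chosen freely on some interval $I$ without crossings.

Along the gradient lines of $\varphi$, we have $\mathrm d\mathsf y/\mathrm dt=Q\mathsf y+O(|\mathsf y|^2)$. The linearized flow moves the ellipsoid $\{\mathsf E^{-1}\mathsf y\cdot\mathsf y\leq1\}$ according to $\dot{\mathsf E}=Q\mathsf E+\mathsf EQ$. Every smooth path of positive definite matrices solves this equation for a unique symmetric $Q$. We can thus choose $Q$ on $I$, and a solution $\mathsf E$, so that at each vertex the ellipsoid is the projection of the unit ball of $T_{x_v}W$. For a closed thread, we require instead that the ellipsoid return to itself.

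Next, we add to $\varphi$ a function $h\vartheta(t)$, where $\vartheta'$ is supported in $I$ and $\vartheta$ is bounded with all its derivatives uniformly in $h$. We choose it so that $fe^{i\varphi/h}=c_j^\pm e^{i\varphi_v/h}$ on the wall at each vertex end, where $c_j^\pm$ is the amplitude of that leg. For a closed thread, we choose it so that $e^{i\varphi/h}$ is single valued.

We now define
\[
a'=|\nabla\varphi|^{-2}\quad\text{for }|\mathsf y|\leq\sigma_0,
\]
and we interpolate between this function and $\tilde a$ for $\sigma_0\leq|\mathsf y|\leq2\sigma_0$. Elsewhere $a'=\tilde a$. Nothing changes near crossings and vertices, so the definition is consistent for small $\sigma_0$. Up to $O(h)$, the function $\tilde a|\nabla\varphi|^2-1$ vanishes on the thread, and its gradient there is bounded by $C$ times the curvature. Hence
\[
\|a'-a\|_{\mathscr C^1}\leq C\eps+O(\sigma_0)+O(h/\sigma_0).
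\]
We fix $\eps$, independently of the family, so that \eqref{res} holds for $a'$ when $\sigma_0$ and then $h$ are small.

\medskip\noindent{\it Step 4. The test function.}
Let $\psi\geq0$ be a nonzero even function in $\mathscr C_c^\infty(\R)$, and let $\sigma\ll\sigma_0$. Along each thread, solve the transport equation
\begin{equation}\label{transport}
2a'\nabla\varphi\cdot\nabla A+\dv(a'\nabla\varphi)A=0,
\end{equation}
with $A$ equal to a positive multiple of $\psi(|\mathsf E^{-1/2}\mathsf y|/\sigma)$ on one cross section. We normalize $A$ so that the divergence free field $a'A^2\nabla\varphi$ has flux $1$. As $\sigma\to0$, $A$ has the same form on every cross section, up to $o(1)$ in $L^2$. By the choice of $\mathsf E$, its trace at a vertex is $Z_j^{-1/2}\psi_v+o(1)$, where $\psi_v$ is $\psi(|x-x_v|/\sigma)$ normalized in $L^2(W)$. On a closed thread, $A$ returns to itself up to $o(1)$.

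Let $u$ be the sum over the threads of the functions $fAe^{i\varphi/h}$, with the following three corrections.
\begin{itemize}
\item Extend the state at each vertex to a smooth family of states over the points $(x,\nabla\varphi_v(x))$. With a cutoff in $t$, replace the wave on each leg near the vertex by the one whose amplitude solves \eqref{transport} and whose trace is exactly $Z_j^{-1/2}c_j^\pm\psi_ve^{i\varphi_v/h}$. The two amplitudes differ by $o(1)$ in $L^2$. Close up the closed threads in the same way.
\item At a vertex on $S$ with $r_1<0$, add on the side $1$ the evanescent wave $\alpha\psi_v\exp((i\varphi_v-z\sqrt{-r_1})/h)$, cut off away from the wall. Here $z$ is the distance to the wall.
\item The function is now continuous and vanishes on $\partial\Omega$. The jump of $ha'\partial_nu$ across $S$ has the form $hk_ve^{i\varphi_v/h}$ near each vertex, with $k_v$ smooth and bounded with its derivatives as $h\to0$. Remove it by adding on one side a smooth multiple of $k_ve^{i\varphi_v/h}ze^{-z/h}$.
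\end{itemize}
Then $u\in D(L_{a'})$. The last two corrections contribute $O(h^{1/2})$ to $\|u\|$ and $O(h^{3/2})$ to $\|(h^2L_{a'}-1)u\|$. The overlaps of the beams carry a part $O(\sigma)$ of their mass. Letting $h\to0$ and then $\sigma\to0$, we obtain from the eikonal and transport equations
\begin{gather*}
\int_\Omega\Phi|u|^2\ud x\to\sum\int\Phi f^2\ud t,\qquad
\|\theta\,ha'\partial_\nu u\|^2\to\sum\theta^2|\beta|^2,\\
h^{-2}\|(h^2L_{a'}-1)u\|^2\to4\sum\int|f'|^2\ud t .
\end{gather*}
By \eqref{res}, the left-hand side of \eqref{th2} is at most $4K$ times that of \eqref{th1}. We conclude by letting $\delta\to0$.
\end{proof}

\begin{corollary}\label{rough}
There is a function $B:\Sigma^\circ\to\R$ such that $|B(p)|\leq C_0/d(p)$ and
\begin{equation}\label{Be}
\int B\ud D_e\geq G_e\quad\text{for every element }e .
\end{equation}
\end{corollary}

\begin{proof}
On the space of finitely supported measures on $\Sigma^\circ$, consider
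\[
\mathcal N_1(D)=\inf\Big\{\mathcal N\Big(D+\sum t_eD_e\Big)-\sum t_eG_e\Big\},
\]
the infimum being over finite families and $t_e\geq0$. This functional is sublinear, and $-\mathcal N\leq\mathcal N_1\leq\mathcal N$ by \eqref{net}. By the Hahn--Banach theorem, it dominates a linear form, which is given by a function $B$. Since $\mathcal N_1(-D_e)\leq-G_e$, we get \eqref{Be}.
\end{proof}

\subsection{Behavior of $B$ near the walls}

The networks contain no ray tangent to a wall. We now show how to imitate such rays by many small bounces.

A point $p=q_j^\pm$ with $r_j=0$ is called \emph{glancing}. In the coordinates $(x',z)$ of Section \ref{sec-suff}, the geodesic equation reads
\[
\ddot x'=\mathsf f,\qquad\ddot z=-\mathsf g,
\]
where $\mathsf f$ and $\mathsf g$ are continuous functions of position and velocity. A \emph{broken $\delta$-ray} is a finite succession of $\delta$-rays in $\overline{\Omega_j}$, connected by reflections $q_j^-\mapsto q_j^+$ at transversal points. Its \emph{impulse} is the sum of $2\sqrt{r_j}$ over the reflections.

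\begin{lemma}\label{bounce}
Let $p\in\Sigma_j$ be glancing, let $p_k\in\Sigma^\circ$ tend to $p$, and let $\delta>0$.
\begin{itemize}
\item[(i)] Assume that $\mathsf g(p)<0$. On a short time interval, any geodesic issued from $p$ is a limit of broken $\delta$-rays issued from the $p_k$, whose impulses tend to $0$.
\item[(ii)] Assume that $\mathsf g(p)\geq0$. Let $x'(t)$ be a $\mathscr C^{1,1}$ curve with the initial position and velocity of $p$, such that $\ddot x'(t)\to\mathsf f(p)$ as $t\to0$. There is $c>0$ such that the following holds for all small $\tau>0$. If $0\leq z_*\leq c\tau^2$ and $|v_*|\leq c\tau$, then there are broken $\delta$-rays issued from the $p_k$ whose endpoints lie in $\Sigma^\circ$ and tend to the point with position $(x'(\tau),z_*)$ and direction $(\dot x'(\tau),v_*)$. For large $k$, they stay within $O(\tau)$ of $p$, their length is $\tau+o(\tau)$, and their impulse is $(\mathsf g(p)/a_j+O(\delta))\tau$.
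\end{itemize}
\end{lemma}

\begin{proof}
In both cases, we build curves whose speed is close to $1$ and whose acceleration is close to that of a geodesic, and we then parametrize them by arc length. Near $p$, a reflection with $r_j>0$ is transversal, because $a$ jumps across $S$.

For (i), add to the geodesic the small affine function of $t$ which gives it the initial data $p_k$. Since $\ddot z>0$, the resulting curve needs at most one reflection, with a normal velocity tending to $0$. After it, we continue with a new small affine correction. A tangential contact is removed by an arbitrarily small change of the acceleration.

For (ii), the tangential component is $x'(t)$ plus a small affine function. The normal component is the height of a ball bouncing elastically under the gravity $\mathsf g_1=\mathsf g(p)+\delta'$, where $\delta'$ is a small multiple of $\delta$. Left alone, the ball moves periodically, with a takeoff speed $v_k>0$ tending to $0$. By raising the gravity by at most $\delta'$ during one descent, we multiply the takeoff speed by any factor in $[1,(1+\delta'/\mathsf g_1)^{1/2}]$. A flight with takeoff speed $v$ lasts at most $2v/\mathsf g_1$. Summing a geometric series, we can therefore reach any point of the parabola with takeoff speed $v\geq v_k$ within a time $C_\delta v$.

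The target $(z_*,v_*)$ lies on the parabola with $v^2=v_*^2+2\mathsf g_1z_*$. We choose $c\leq\delta$ so small that $C_\delta v\leq\tau/2$. We first let the ball bounce freely and then raise it, so that it reaches the target at a time $\tau+O(v_k)$. If $v=0$, we only let it bounce. The sum of the jumps of $\dot z$ is the integral of the gravity plus the change in $\dot z$, which is $(\mathsf g(p)+O(\delta))\tau$. Since $\dot z=a_j\,\xi\cdot n_j$ at unit speed, this gives the impulse.
\end{proof}

We denote by $B^*$ and $B_*$ the upper and lower semicontinuous envelopes of $B$ on $\Sigma$.

\begin{lemma}\label{envelopes}
The function $B$ is bounded. Along every $\eps/2$-ray from $p$ to $p'$,
\begin{equation}\label{E1}
B_*(p')\geq B^*(p)+\int\Phi\ud t .
\end{equation}
For every transversal state,
\begin{equation}\label{E2}
\sum_{j\text{ open}}\big(|c_j^+|^2B^*(q_j^+)-|c_j^-|^2B_*(q_j^-)\big)\geq-K\theta^2|\beta|^2 .
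\end{equation}
Finally, whenever $r_j>0$,
\begin{equation}\label{E3}
R_j(q):=\frac{B^*(q_j^+)-B_*(q_j^-)}{2\sqrt{r_j}}\geq-C .
\end{equation}
\end{lemma}

\begin{proof}
Consider first a reflection on the side $j$ with $r_j>0$ small, and take a state with $|c_j^\pm|=1$. If two sides are open, then $j=1$ and $r_2\geq c>0$. In this case we choose $\alpha=0$, so that $|c_2^\pm|^2=Z_1/Z_2\leq C\sqrt{r_1}$. We take the legs on the side $2$ of a fixed length, so that $B$ is bounded at their ports. On $\partial\Omega$, we have $|\beta|^2=4Z_j$. In every case, \eqref{Be} shows that, along a broken $\eps$-ray whose reflections all have small $r_j$,
\begin{equation}\label{almost}
B(\text{end})\geq B(\text{start})-C(\text{length}+\text{impulse}).
\end{equation}

Let us show that $B^*(p)<\infty$ for each $p$ over a wall. If $p$ is strictly outgoing, we follow the rays from nearby points for a fixed time and use the bound $C_0/d$. If $p$ is glancing, we use \eqref{almost} and Lemma \ref{bounce}, with $z_*=c\tau^2$ in case (ii).

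Now let $p=q_j^-$ be strictly incoming. From a nearby point, a short $\eps$-ray reaches the wall at a transversal point. We complete it to a junction with no other incoming weight and with short outgoing legs. The outgoing weights add up to the incoming one. Hence \eqref{Be} gives $B^*(p)\leq C+\max_iB^*(q_i^+)$, which is finite by the previous cases.

By compactness, $B$ is bounded above. The set of elements is invariant under time reversal, so $-B(x,-\xi)$ also satisfies \eqref{Be}. Thus $B$ is bounded below.

To prove \eqref{E1}, take any points of $\Sigma^\circ$ tending to $p$ and to $p'$. Adding small cubic polynomials to the given ray and reparametrizing, we join them by $\eps$-rays, to which \eqref{Be} applies. Inequality \eqref{E2} follows from \eqref{Be} by shrinking the legs. Finally, \eqref{E3} follows from \eqref{almost} when $r_j$ is small, and from the boundedness of $B$ otherwise.
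\end{proof}

We define a bounded Borel function $\widehat B$ on the union of $\Sigma_j$ and the chords. It equals $B_*$ at strictly incoming points and $B^*$ at the other points of $\Sigma_j$, and it is affine on each chord. If $r_j>0$, its slope along the chord is $R_j(q)$.

If $r_j(q)=0$, we define $R_j(q)$ as the infimum of $\liminf R_j(q_k)$ over the sequences $q_k\to q$ such that
\[
r_j(q_k)>0\qquad\text{and}\qquad\widehat B\big((q_k)_j^\pm\big)\to\widehat B(q_j^\pm)\ \text{ for both signs}.
\]
We put $R_j(q)=+\infty$ if there is no such sequence. This is a lower semicontinuous function of the pair $(q,\widehat B(q_j^\pm))$, hence a Borel function of $q$, and $R_j\geq-C$. We use the convention $\infty\cdot0=0$.

The next two lemmas say that $\widehat B$ behaves like a multiplier, with $R_j$ in place of $b_j'$.

\begin{lemma}\label{wall}
For every wall state with $\theta(x)=0$, we have $\sum_{j\text{ open}}\big(\mean{\widehat B}_jJ_j+R_jP_j\big)\geq0$.
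\end{lemma}

\begin{proof}
For a transversal state, this is \eqref{E2} combined with \eqref{flux}. Suppose that $r_j=0$ and $R_j<\infty$. Take a sequence $q_k$ realizing $R_j$, and states over $q_k$ converging to the given one. In \eqref{E2}, the contribution of the side $j$ tends to $\mean{\widehat B}_jJ_j+R_jP_j$. If another side is open, it is the side $2$, and $r_2>0$. Its contribution is upper semicontinuous, because $B^*$ and $-B_*$ are. So the inequality passes to the limit.

If $R_j=\infty$ and $P_j>0$, there is nothing to prove. If $P_j=0$ and the state is nonzero, then $\beta=0$, $x\in S$ and $j=1$. We take any transversal $q_k\to q$ with $r_1>0$, keeping $(\alpha,\beta)$ fixed. The weights $|c_1^\pm|^2=Z_1|\alpha|^2/4$ tend to $0$. Since $B$ is bounded, we conclude as before.
\end{proof}

A \emph{generalized ray} is a right continuous curve $p:(0,T)\to\Sigma_j$ of bounded variation such that
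\[
\mathrm dp=X(p)\ud t+(0,n_j)\ud\ell ,
\]
where $\ell$ is a finite nonnegative measure carried by the times at which $x(t)\in W$.

\begin{lemma}\label{monotone}
Along every generalized ray,
\[
\widehat B(p(T-))-\widehat B(p(0+))\geq\int_0^T\Phi\ud t+\int R_j\ud\ell .
\]
\end{lemma}

\begin{proof}
\noindent{\it Step 1. Contacts with the wall.}
The jumps of $\xi$ are normal and preserve its length. So $\dot z(t+)=-\dot z(t-)$ at every contact time. Such a time is either an isolated reflection, with $\ell(\{t\})=2\sqrt{r_j}$, or a time at which $p$ is continuous and glancing.

Consider a glancing time, taken as the origin, and let $\mathsf g_0=\mathsf g(p(0))$. Near it, $\ddot x'=\mathsf f$ and $\mathrm d\dot z=-\mathsf g\ud t+a_j\ud\ell$. If $\mathsf g_0<0$, then $z>0$ for small $t>0$, and the curve leaves along a geodesic. If $\mathsf g_0\geq0$, set $\mathsf e=\frac12\dot z^2+\mathsf g_0z$. The measure $\ell$ does not contribute to $\mathrm d\mathsf e$, because $\dot z(t+)+\dot z(t-)=0$ at contact times. Thus
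\[
|\dot{\mathsf e}|\leq|\mathsf g-\mathsf g_0|\sqrt{2\mathsf e},
\]
which gives $\dot z(\tau)=o(\tau)$ and $z(\tau)=o(\tau^2)$.

In both cases, $\ell((0,\tau])=\tau\max(\mathsf g_0,0)/a_j+o(\tau)$. Consequently, the restriction of $\ell$ to the glancing times is absolutely continuous, with density $\max(\mathsf g,0)/a_j$. Moreover, Lemma \ref{bounce} applies with the target $p(\tau)$, for all small $\tau$.

\medskip\noindent{\it Step 2. A monotone function.}
Let $F(t)=B^*(p(t))$ and $H(t)=F(t)+C_1(t+\ell((0,t]))$. We claim that $H$ is nondecreasing if $C_1$ is large. It suffices to check, for every $t$, that $\limsup_{s\uparrow t}H(s)\leq H(t)$ and that $H(t+\tau)\geq H(t)$ for small $\tau>0$.

The first property follows from \eqref{E1} and \eqref{E3} at a reflection, and from upper semicontinuity at the other times. The second follows from \eqref{E1} unless $t$ is glancing. In that case, choose $p_k\to p(t)$ with $B(p_k)\to F(t)$, and apply \eqref{almost} to the broken rays of Lemma \ref{bounce}. This gives $F(t+\tau)\geq F(t)-C\tau$, and the claim follows.

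Hence $F$ has bounded variation. By Step 1, the singular part of $\mathrm dF$ is nonnegative away from the reflections. At a reflection, \eqref{E1} shows that the jump of $F$ is at least $R_j\,\ell(\{t\})$.

\medskip\noindent{\it Step 3. The derivative of $F$.}
Off the walls, $F'\geq\Phi$ almost everywhere, by \eqref{E1}. Glancing times with $\mathsf g<0$ are isolated on the right, hence countable. Let $t$ be a glancing time with $\mathsf g\geq0$ at which $F$ is differentiable, and let $R'<R_j$ be finite.

Consider again the broken $\delta$-rays of Step 2, with $\delta\leq\eps/2$. By \eqref{E1} and \eqref{E3}, the function $\widehat B$ decreases by at most $C\tau$ between any two of their points. As $k\to\infty$, its initial value tends to $F(t)$, and its final value has upper limit at most $F(t+\tau)$. Thus all its values are within $O(\tau)$ of $F(t)$. By the definition of $R_j$ at glancing points, the slope at each reflection exceeds $R'$ when $\tau$ is small and $k$ is large. Adding the increments of $\widehat B$, we get
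\[
F(t+\tau)-F(t)\geq\Phi\,\tau+R'\big(\mathsf g/a_j+O(\delta)\big)\tau+o(\tau).
\]
Letting successively $\tau\to0$, $\delta\to0$ and $R'\uparrow R_j$, we obtain $F'(t)\geq\Phi+R_j\,\mathsf g/a_j$.

We have proved that $\mathrm dF\geq\Phi\ud t+R_j\ud\ell$. The arguments of Step 2 also give $F(0+)\geq\widehat B(p(0+))$ and $F(T-)\leq\widehat B(p(T-))$, which ends the proof.
\end{proof}

\subsection{End of the proof of Theorem \ref{main}}

We need the following result of Smirnov \cite[Theorems A and C]{Smirnov}.

\begin{theorem}\label{smirnov}
Let $\mathbf T$ be a compactly supported $\R^N$-valued measure on $\R^N$ whose divergence is a finite measure. There is a finite nonnegative measure $\Pi$ on the set of rectifiable curves $\gamma$, parametrized by arc length, such that
\[
\int V\cdot\mathrm d\mathbf T=\iint V(\gamma)\cdot\dot\gamma\ud s\ud\Pi,\qquad
\int\phi\ud|\mathbf T|=\iint\phi(\gamma)\ud s\ud\Pi
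\]
for all bounded Borel $V$ and $\phi$. In particular, $\dot\gamma=(\mathrm d\mathbf T/\mathrm d|\mathbf T|)(\gamma)$ almost everywhere on almost every curve, and $\dv\mathbf T=\int(\delta_{\mathrm{start}}-\delta_{\mathrm{end}})\ud\Pi$.
\end{theorem}

Suppose that $a$ has no multiplier. Let $\Sigma_0$ be the part of $\Sigma$ where $x\notin\omega$. Let $\mathcal W_0$ be the set of wall states with $x\notin\omega\cup\Gamma$ and $|\alpha|^2+|\beta|^2=1$. Both sets are compact. By \eqref{M2bis}, the linear space of pairs $(Xb,\mathcal Bb)$ contains no positive function on $\Sigma_0\sqcup\mathcal W_0$. The Hahn--Banach theorem therefore gives nonnegative measures $\mu$ on $\Sigma_0$ and $\pi$ on $\mathcal W_0$, not both zero, such that
\begin{equation}\label{balance}
\int Xb\ud\mu+\int\mathcal Bb\ud\pi=0\qquad\text{for all }b .
\end{equation}
If $b_j=\xi\cdot n_j$ over $\partial\Omega_j$ for each $j$, then $\mathcal Bb=\sum P_j>0$. Hence $\mu\neq0$.

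Fix $j$, and let $\mathcal W_j\subset\mathcal W_0$ be the set of states at which $\Omega_j$ is an open side. Let $\mathsf m_j$ be the integral over $\mathcal W_j$, with respect to $P_j\ud\pi$, of the uniform probability measure on the chord $[q_j^-,q_j^+]$. Set
\[
\mathbf T_j=X\,\mu|_{\Sigma_j}+(0,n_j)\,\mathsf m_j .
\]
Identity \eqref{balance} says that
\[
\dv\mathbf T_j=\int_{\mathcal W_j}\tfrac12\big(\delta_{q_j^+}+\delta_{q_j^-}\big)J_j\ud\pi ,
\]
so Theorem \ref{smirnov} applies.

The vectors $X$ and $(0,n_j)$ are linearly independent. Thus $\mu|_{\Sigma_j}$ and $\mathsf m_j$ have bounded densities $\lambda$ and $\lambda'$ with respect to $|\mathbf T_j|$. On almost every curve, we have $\dot\gamma=\lambda X+\lambda'(0,n_j)$, and we put $\mathrm dt=\lambda\ud s$ and $\mathrm d\ell=\lambda'\ud s$. In the variable $t$, the curve is a generalized ray, possibly empty, preceded and followed by a piece of a chord. Since $\widehat B$ has slope $R_j$ on the chords, Lemma \ref{monotone} gives
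\[
\widehat B(\mathrm{end})-\widehat B(\mathrm{start})\geq\int(\Phi\lambda+R_j\lambda')\ud s .
\]
Integrating with respect to $\Pi$, we find
\[
-\int_{\mathcal W_j}\mean{\widehat B}_jJ_j\ud\pi\geq\int_{\Sigma_j}\Phi\ud\mu+\int_{\mathcal W_j}R_jP_j\ud\pi .
\]
We sum over $j$. Since $\Phi=1$ on $\Sigma_0$ and $\theta=0$ on $\mathcal W_0$, Lemma \ref{wall} yields $\mu(\Sigma_0)\leq0$. This contradiction proves Theorem \ref{main}. \qed

\section{Consequences and examples}\label{sec-appl}

\subsection{Generic coefficients: proof of Corollary \ref{generic}}

Let $\mathscr F_n$ be the set of $a\in\mathscr A$ for which \eqref{res} holds with $K=n$. This set is closed. Indeed, let $a^k\to a$ and $u\in D(L_a)$. The functions $u_k=L_{a^k}^{-1}L_au$ converge to $u$ weakly in each $H^2(\Omega_j)$, and $L_{a^k}u_k=L_au$. So, for fixed $h$, every term of \eqref{res} converges.

By Proposition \ref{hautus}, the set of observable coefficients is $\bigcup_n\mathscr F_n$. By Theorem \ref{main}, the set of coefficients with a multiplier is the union of the interiors of the $\mathscr F_n$. The two sets agree outside $\bigcup_n\partial\mathscr F_n$, which is a countable union of closed sets with empty interior. Baire's theorem concludes the proof. \qed

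\subsection{Convex inclusions: proof of Proposition \ref{prop-convex}}

Let $\varrho$ be the signed distance to $S=\bigcup\partial O_i$, positive outside the inclusions. Near $S$, it is smooth and its Hessian is nonnegative. Let $\phi\geq0$ be a cutoff function supported in this region and in $\Omega$, equal to $1$ near $S$. With $M=2\sup_\Omega|x|$, we set
\[
b=x\cdot\xi+M\sigma\phi\arctan\Big(\frac{\xi\cdot\nabla\varrho}\sigma\Big)+\sigma'\phi\,\xi\cdot\nabla|\varrho| .
\]
By convexity, $Xb\geq1-CM\sigma-C\sigma'$, uniformly for $\delta_0\leq1$. We fix $\sigma,\sigma'>0$ so small that (M1) holds. On $\partial\Omega\setminus\Gamma$, we have $b_j'=-x\cdot\nu\geq0$.

On $S$, the side $1$ is the inclusion. We have $\mean b_1=\mean b_2=x\cdot\eta$, and
\[
b_1'=\sigma'-k(r_1),\qquad b_2'=\sigma'+k(r_2),\qquad
k(r)=x\cdot n_2+M\,\frac{\arctan(\sqrt r/\sigma)}{\sqrt r/\sigma}.
\]
The function $k$ is Lipschitz, and $k(r)\geq0$ for $r\leq\sigma^2$. Also $0<r_2-r_1\leq\delta_0$. Take $\delta_0\leq\sigma^2$. If $r_1<0$, then $r_2\leq\sigma^2$ and $b_2'\geq0$.

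If both sides are open and $|\alpha|^2+|\beta|^2=1$, then
\[
\mathcal Bb\geq k(r_2)(P_2-P_1)+(\sigma'-C\delta_0)P_1+\sigma'P_2 .
\]
By \eqref{P2P1}, we have $0\leq P_2-P_1\leq C\delta_0$. If $r_2\leq\sigma^2$, all three terms are nonnegative for small $\delta_0$. If $r_2>\sigma^2$, then $P_2\geq c\sigma^2$, and the last term dominates the first for small $\delta_0$. So $b$ is a multiplier, and Theorem \ref{main} applies. \qed

\subsection{Trapping by interference: proof of Proposition \ref{prop-michelson}}

The example is a Michelson interferometer, closed by a third mirror and observed through its dark port. We write $x=(s,z)\in\R^2$. Choose constants $a_1>a_2>0$ and $\eta>0$ such that $r_1>0$ and $Z_1\neq Z_2$. Set
\[
\xi^1=(\eta,-\sqrt{r_1}),\qquad\xi^2=(\eta,\sqrt{r_1}),\qquad\xi^3=(\eta,-\sqrt{r_2}).
\]
Let $Y$ be the union of the three \emph{arms} $[0,-a_1\xi^1]$, $[0,a_1\xi^2]$ and $[0,a_2\xi^3]$.

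Let $S$ be a smooth closed curve in $\{z\leq0\}$ which coincides with $\{z=0\}$ near the origin and surrounds the rest of the third arm. Let $\Omega$ be a smooth domain containing $S$, with one hole inside $S$. We choose it so that each arm lies in $\Omega$ except for its tip, and so that $\partial\Omega$ is flat and perpendicular to the arm near that tip. We put $a=a_1$ outside $S$ and $a=a_2$ inside. Finally, let $Y_\delta$ be the closed $\delta$-neighborhood of $Y$, with $\delta$ small, and let $\chi=\dist(\cdot,Y_\delta)$.

\medskip\noindent{\it Every ray is partly observed.}
In $Y_\delta$, the walls consist of four short flat pieces. A ray going from one piece to another inside $Y_\delta$ follows an arm, up to an angle $O(\delta)$. So, unless a fixed part of its energy has already entered $\omega$, every ray has a branch which reaches $S$ along an arm within a bounded time, with a fixed part of the energy. If this branch arrives along the second or third arm, it sends a fixed fraction in a direction close to $(-\eta,-\sqrt{r_2})$, because $Z_1\neq Z_2$. This direction leads out of $Y_\delta$. If it arrives along the first arm, it feeds the other two, and we are back to the previous case.

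\medskip\noindent{\it Observability fails.}
Let $\mathsf r=(Z_1-Z_2)/(Z_1+Z_2)$. Let $s_k(x)$ be the abscissa of the projection of $x$ on $\{z=0\}$ along $\xi^k$. For a nonzero real $\psi\in\mathscr C_c^\infty(\R)$ supported near $0$, and for $1/h\in\pi\mathbb N$, set
\[
u_k=\psi(s_k(x))\sin(\xi^k\cdot x/h)
\]
near the $k$-th arm, on the side of $S$ containing this arm, and $u_k=0$ elsewhere.

The function $u=u_1+\mathsf ru_2+(1+\mathsf r)u_3$ is continuous and supported in $Y_\delta$. It vanishes on $\partial\Omega$, because $|\xi^k\cdot x|=1$ on the $k$-th mirror. Since $\xi^k\cdot\nabla s_k=0$, we have $-h^2a_j\Delta u-u=O(h^2)$ in each $\Omega_j$. Since $Z_1(1-\mathsf r)=Z_2(1+\mathsf r)$, the jump of $ha\,\partial_zu$ across $S$ is $O(h)$. We remove this jump as in Step 4 of the proof of Proposition \ref{network}. This gives $u\in D(L_a)$ with
\[
\|u\|\geq c,\qquad\chi u=0,\qquad\|(h^2L_a-1)u\|=O(h^{3/2}).
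\]
Hence \eqref{res} fails for every $K$, and Proposition \ref{hautus} shows that $a$ is not observable. \qed

\end{document}
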